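\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\q}[1]{\mathcal{#1}}
\newcommand{\e}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{nb}{Remark}
\allowdisplaybreaks

\title{Soliton resolution for 2D equivariant wave maps\\ with general targets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $g$ be a $C^2$ function with isolated zeros, and $f=gg'$. We prove that every bounded, finite energy solution of
\[ u_{tt}-u_{rr}-\frac1r u_r=-\frac{f(u)}{r^2} \]
decomposes, continuously in time, into rescaled harmonic maps, a radiation term and an error which tends to zero in energy. The slopes of $g$ at its zeros are arbitrary and may vanish. The main step is a rigidity theorem: a solution which does not radiate is stationary, whatever it does on the axis $r=0$.

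The method also gives the decomposition, along a subsequence of any sequence of times, for smooth equivariant wave maps into a compact manifold carrying an isometric circle action with isolated fixed points.
\end{abstract}

\section{Introduction}

We are interested in the final behavior of finite energy solutions to
\begin{equation}\label{wm}
u_{tt}-u_{rr}-\frac1r u_r=-\frac{f(u)}{r^2},\qquad f=gg'.
\end{equation}
This equation governs equivariant wave maps from $\R^{1+2}$ to the surface with metric $d\rho^2+g^2(\rho)d\theta^2$. The choice $g=k\sin$ gives $k$-equivariant maps to the round sphere, and $g=1-\rho^2$ gives the radial 4D Yang-Mills equation.

C\^ote, Kenig and Merle \cite{CKM} showed that topologically trivial solutions scatter if their energy is below $E(Q)+\delta$, where $Q$ is a harmonic map of least energy and $\delta>0$ is small. They assumed $g'(0)\in\{1,2\}$ and sign conditions on $g'$. They conjectured that $\delta=E(Q)$, and that these assumptions can be removed. The threshold $2E(Q)$ was obtained in \cite{CKLS} for the sphere and in \cite{Co} for general $g$ with $g'(0)\in\{1,2\}$. For threshold theorems without symmetry, see \cite{ST,LO,OT}.

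Above the threshold, harmonic maps can bubble off \cite{Str}, and one expects soliton resolution. For general $g$, this is known along one well chosen sequence of times, by C\^ote \cite{Co} and Jia and Kenig \cite{JK}, when $|g'|\in\{1,2\}$ at every zero of $g$ (\cite{JK} also indicates an extension to nonzero integer slopes). For all times, it is known for the round sphere and for Yang-Mills: see Duyckaerts, Kenig, Martel and Merle \cite{DKMM} for $k=1$, Collot, Duyckaerts, Kenig and Merle \cite{CDKM1} for $k=2$ and Yang-Mills, and Jendrej and Lawrie \cite{JL} for every $k$. These proofs rest on a precise analysis of the interaction between neighboring bubbles.

Here we prove soliton resolution for all times and for every $g$ with isolated zeros. The target may thus have conical points of any angle, and cusps. We never compute an interaction between bubbles. For this reason the argument also covers compact targets of any dimension, whose harmonic maps are neither explicit nor nondegenerate.

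As in the work of Duyckaerts, Kenig and Merle \cite{DKM}, the problem is reduced to the rigidity of non-radiative solutions. We prove this rigidity with the monotonicity formula attached to the scaling vector field, which was used in \cite{ST} and, in self-similar variables, in \cite{KM}. We send the vertex of the cone to infinity, in both time directions. The difficulty is the flux which enters the cone. For integer slopes it can decay very slowly, because of the resonance discussed in \cite{CDKM2}. The key observation is that the resonant part of this flux has a favorable sign (Lemma \ref{flux}).

A two-ended argument with a self-similar energy was recently used by Chen, Holmer and Shen \cite{CHS} for the 3D quintic wave equation, also without nondegeneracy assumptions. We also borrow integration along light rays from \cite{CTZ,STZ92}, and the combined use of two virial identities from \cite{CKM,JK}.

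\subsection{Statement of the results}

{\bfseries Notations and Assumptions.} Our standing assumption on $g$ is
\begin{enumerate}
\item[(A)] $g\in C^2(\R)$, and the set $\q Z$ of its zeros is discrete.
\end{enumerate}
Let $G(\rho)=\int_0^\rho|g|$. For functions of $r$, $L^2$ stands for $L^2(rdr)$, and $\|u\|_H^2=\|u_r\|_{L^2}^2+\|u/r\|_{L^2}^2$. We write
\[ [u]=\Big(u_t,u_r,\frac{g(u)}r\Big),\qquad e=|[u]|^2,\qquad E_a^b(u)=\int_a^b e\,rdr,\qquad E=E_0^\infty . \]
A \emph{solution} is a function with $(u,u_t)$ continuous in time with values in $(H^1_\loc\times L^2_\loc)(0,\infty)$, which satisfies \eqref{wm} in the sense of distributions for $r>0$. It is a \emph{wave map} if moreover $t\mapsto[u](t)$ is continuous in $L^2$ and $E(u(t))$ is constant. If $G(\pm\infty)=\pm\infty$, every wave map is bounded, by \eqref{ptw} below.

A \emph{harmonic map} is a non-constant, bounded, stationary solution $Q$ of finite energy. The quantity $r^2Q_r^2-g^2(Q)$ is constant, hence zero. So $Q$ is monotone, joins two consecutive points of $\q Z$, and is determined by $Q(0)$ and $Q(\infty)$ up to scaling.

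Given $k>0$, $W(t)$ denotes the flow of $v_{tt}-v_{rr}-v_r/r+k^2v/r^2=0$ on $H\times L^2$. Finally, for a solution on $[0,T)$, let
\[ \varrho(t)=t/2\ \text{ if }T=\infty,\qquad \varrho(t)=(T-t)/2\ \text{ if }T<\infty. \]

\begin{thm}\label{th1}
Assume {\rm(A)}, and let $u$ be a bounded wave map on $[0,T)$, $0<T\le\infty$. There exist $J\ge0$, zeros $\ell_0,\dots,\ell_J$ of $g$, harmonic maps $Q_1,\dots,Q_J$ with $Q_j(0)=\ell_{j-1}$ and $Q_j(\infty)=\ell_j$, and continuous positive functions $\lambda_1,\dots,\lambda_J$, such that as $t\to T$,
\begin{gather}
\lambda_j(t)/\lambda_{j+1}(t)\to0\qquad(1\le j\le J,\ \lambda_{J+1}=\varrho),\label{r1}\\
\Big\|[u](t)-\sum_j[Q_j(\cdot/\lambda_j(t))]-\q R(t)\Big\|_{L^2}\to0,\label{r2}\\
\Big\|u(t)-u_0^*-\sum_j\big(Q_j(\cdot/\lambda_j(t))-\ell_j\big)\Big\|_{L^\infty}\to0 .\label{r3}
\end{gather}
The radiation is given as follows.
\begin{itemize}
\item If $T=\infty$, then $u_0^*=\ell_J$ and $\q R(t)=r^{-1/2}F(r-t)\,(1,-1,0)$ for some $F\in L^2(\R)$.
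\item If $T<\infty$, then $\q R=[u^*]$ for a pair $u^*=(u_0^*,u_1^*)$ of finite energy, with $u_0^*(0)=\ell_J$.
\end{itemize}
If $g'(\ell_j)\ne0$ for $0\le j\le J$, then
\begin{equation}\label{r4}
(u,u_t)(t)-\sum_j\big(Q_j(\cdot/\lambda_j(t))-\ell_j,0\big)-u^*(t)\to0\quad\text{in }H\times L^2 .
\end{equation}
Here $u^*(t)=u^*$ if $T<\infty$. If $T=\infty$, $u^*(t)=(\ell_J,0)+W(t)(u_0^+,u_1^+)$ with $k=|g'(\ell_J)|$ and $(u_0^+,u_1^+)\in H\times L^2$.
\end{thm}

The theorem of \cite{CKM} corresponds to $J=0$, and we obtain it in the form conjectured there.

\begin{cor}\label{cor1}
Assume {\rm(A)}, $g\in C^3$, $g(0)=0$ and $k=|g'(0)|>1/2$. Let $C^-<0<C^+$ be the zeros of $g$ next to $0$, with $C^\pm=\pm\infty$ if there is none, and let $E_*=2\min|G(C^\pm)|\in(0,\infty]$. If $(u_0,u_1)\in H\times L^2$ has energy less than $2E_*$, the corresponding wave map is global and scatters in $H\times L^2$ in both time directions. Moreover $\iint|u|^{2+3/k}r^{-2}drdt<\infty$.
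\end{cor}

Theorem \ref{th1} relies on the following statement, in which nothing is required at $r=0$ and the energy need not be conserved.

\begin{thm}\label{th2}
Assume {\rm(A)}. Let $U$ be a bounded solution on $\R\times(0,\infty)$ with $\sup_tE(U(t))<\infty$. Suppose that for every $A>0$,
\[ \lim_{t\to\pm\infty}\int_{|t|-A}^{|t|+A}(U_t^2+U_r^2)\,rdr=0 . \]
Then $U_t\equiv0$.
\end{thm}

Now let $M\subset\R^d$ be a smooth compact Riemannian manifold, isometrically embedded. Let $(\Gamma_\theta)$ be an isometric action of the circle on $M$, with generator $Y$, and set $g=|Y|$. A map $\Psi:\R^{1+2}\to M$ is equivariant if $\Psi(t,re^{i\theta})=\Gamma_\theta u(t,r)$. Harmonic maps and $[u]$ are defined as before.

\begin{thm}\label{th3}
Suppose that $Y$ has finitely many zeros. Let $\Psi$ be a smooth equivariant wave map of finite energy on $[0,T)\times\R^2$. There exist $u_0^*$ and $\q R$ as in Theorem \ref{th1}, now vector valued, such that \emph{every} sequence $t_n\to T$ has a subsequence along which \eqref{r1}, \eqref{r2} and \eqref{r3} hold, for some harmonic maps $Q_j$ and scales $\lambda_j(t_n)$. The sum $\sum_jE(Q_j)$ does not depend on the sequence.
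\end{thm}

\begin{nb}
Theorem \ref{th3} appears to be new even for the round sphere, since $u$ is no longer confined to a meridian. On a sphere of revolution, $\langle rQ_r,Y\rangle$ is constant, hence zero. So the harmonic maps are meridians, and they all have the same energy. Then $J$ is fixed, and the decomposition holds for all times with bubbles $\Gamma_{\theta_j(t)}Q_j(\cdot/\lambda_j(t))$.
\end{nb}

\begin{nb}
Under the hypotheses of \cite{CKM}, $E_*=E(Q)$. The case $E_*=\infty$ is their defocusing conjecture. For $k\in\{1,2\}$, Corollary \ref{cor1} is essentially contained in \cite{Co}. The constant $2E_*$ is optimal for the sphere and for Yang-Mills \cite{Je,Ro}; we do not prove that it is optimal for each $g$. Rigidity theorems for non-radiative wave maps were obtained in \cite{DKMM,CDKM1} for the equations considered there.
\end{nb}

\begin{nb}
Theorem \ref{th1} describes any given wave map. We construct wave maps from general data only when $g\in C^3$ and $|g'(u_0(0))|>1/2$ (Section 3; see \cite{STZ94} for smooth targets). We say nothing about maps without symmetry.
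\end{nb}

\section{Energy identities and transport along light rays}

Constants $C$ may depend on $g$ and on the bounds for the solution and its energy. The function $\psi=\sqrt r\,u$ satisfies
\begin{equation}\label{psi}
\psi_{tt}-\psi_{rr}=r^{-3/2}h(u),\qquad h(u)=\frac u4-f(u).
\end{equation}
The right-hand side is locally bounded. Hence d'Alembert's formula applies, and the identities below are justified by mollification.

Let $m=2u_tu_r$ and $\sigma=u_t^2+u_r^2-g^2(u)/r^2$. Then $\partial_t(re)=\partial_r(rm)$ and $\partial_t(rm)=\partial_r(r\sigma)+\sigma-2u_t^2$. For weights $v,w$, this gives
\begin{multline}\label{mult}
\partial_t\big(r(ve+wm)\big)-\partial_r\big(r(vm+w\sigma)\big)\\
=r\Big(v_te+(w_t-v_r)m-w_r\sigma+\frac wr(\sigma-2u_t^2)\Big).
\end{multline}
If $v,w=O(r)$, this can be integrated down to $r=0$ with no boundary term. Indeed, a cut-off at $r\sim\e$ creates an error at most $C\int E_0^{2\e}(u(t))dt$, which tends to $0$. We shall use the two consequences
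\begin{gather}
E_{R+|t|}^{R'-|t|}(u(t_0+t))\le E_R^{R'}(u(t_0))\qquad(0<R<R'\le\infty),\label{speed}\\
\frac d{dt}\int\beta\, r^2m\,dr=-2\int\beta\,u_t^2\,rdr-\int\beta'r^2\sigma\,dr,\label{vir}
\end{gather}
where $\beta(r)$ is Lipschitz with bounded support. We also have
\begin{equation}\label{ptw}
|G(u(r))-G(u(r'))|\le\tfrac12E_r^{r'}(u).
\end{equation}
So a bounded function of finite energy has limits in $\q Z$ at $0$ and $\infty$. The limit at $\infty$ does not depend on time, since $u(t)-u(0)\in L^2$. For a wave map, \eqref{ptw} shows that the limit at $0$ is locally uniform in $t$, hence constant.

Let $u$ be a bounded wave map on $[0,T)$. If $T<\infty$, d'Alembert's formula and \eqref{speed} show that $[u](t)$ converges in $L^2(r>r_0)$ as $t\to T$, for each $r_0>0$. The limit defines a pair $u^*=(u_0^*,u_1^*)$ of finite energy, and we let $\ell=u_0^*(0)$. If $T=\infty$, we let $u_0^*=\ell=u(0,\infty)$. We extend $u$ by $u(t)=u(0)$ for $t<0$, and by $u(t)=u_0^*$ for $t\ge T$. Define
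\[ \q I_\pm u(t,r)=\int_0^\infty\frac{h(u(t\pm s,r+s))}{(r+s)^{3/2}}\,ds . \]

\begin{lem}\label{rays}
There exist $F_\pm\in L^2(\R)$ such that for $0\le t<T$ and almost every $r$,
\begin{equation}\label{R}
\psi_t-\psi_r=F_+(r-t)-\q I_+u,\qquad \psi_t+\psi_r=F_-(r+t)+\q I_-u .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{psi}, $\psi_t+\psi_r-\q I_-u$ depends only on $r+t$. At $t=0$, an integration by parts shows that it equals
\[ \sqrt r\,(u_t+u_r)-\int_r^\infty\Big(\frac{\sqrt s\,u_r(0,s)}2-\frac{f(u(0,s))}{\sqrt s}\Big)\frac{ds}s . \]
This is in $L^2(dr)$ by Hardy's inequality, since $|f(u)|\le C|g(u)|$. If $T<\infty$, $F_+$ is obtained in the same way at $t=T$. If $T=\infty$, note that $\q I_+u=O(r^{-1/2})$. So $F_+(s)$ is the limit of $\sqrt r(u_t-u_r)$ at $r=t+s$ as $t\to\infty$, and Fatou's lemma applies.
\end{proof}

Translating $u$ and $g$ by a constant does not change $F_\pm$. We may therefore always move a given zero of $g$ to the origin.

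\section{Local Cauchy problem}

This section is needed only for \eqref{r4} and Corollary \ref{cor1}. Let
\[ \|v\|_{X(I)}=\|r^{-1/2}v\|_{L^2_t(I;(L^2\cap L^\infty)(dr/r))}. \]

\begin{lem}\label{lwp}
Let $g\in C^3$, $g(0)=0$ and $k=|g'(0)|>1/2$. Then $\|W(t)(u_0,u_1)\|_{X(\R)}\le C\|(u_0,u_1)\|_{H\times L^2}$. For each $A$ there is $\delta_0>0$ with the following property. If $\|(u_0,u_1)\|_{H\times L^2}\le A$, $0\in I$ and $\|W(t)(u_0,u_1)\|_{X(I)}\le\delta_0$, there is a unique wave map in $C(I,H\times L^2)\cap X(I)$ with these data.
\end{lem}

\begin{proof}
By the Hankel transform, a linear wave is a sum of two terms $\int_0^\infty J_k(r\xi)e^{\pm it\xi}a(\xi)\xi^{-1/2}d\xi$, with $\|a\|_{L^2(d\xi)}$ bounded by the norm of the data. Let $a_j$ and $v_j$ be the parts where $\xi\sim2^j$, and let $s=2^jr$. Plancherel's theorem in $t$ and the standard bounds on $J_k$, $J_k'$ give
\begin{align*}
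\|r^{-1/2}v_j\|_{L^2_t}&\le C\min(s^{k-1/2},s^{-1})\|a_j\|,\\
\|r^{1/2}\partial_rv_j\|_{L^2_t}&\le C\min(s^{k-1/2},1)\|a_j\|.
\end{align*}
By the one-dimensional Sobolev inequality,
\[ \|r^{-1/2}v_j\|_{L^2_tL^\infty(r\sim2^i)}\le C\min\big(2^{(i+j)(k-1/2)},2^{-(i+j)/2}\big)\|a_j\| . \]
Summing in $j$ and taking the $\ell^2$ norm in $i$ proves the linear estimate.

Next, $\|v_1v_2/r^2\|_{L^1_tL^2}\le\|v_1\|_X\|v_2\|_X$. The function $f_1(v)=f(v)-k^2v$ satisfies $|f_1(v)-f_1(w)|\le C(|v|+|w|)|v-w|$ on bounded sets. As $H\subset L^\infty$, Duhamel's formula is a contraction for the $X$ norm on the set $\{\|u\|_X\le2\delta_0,\ \|u\|_{L^\infty_tH}\le CA\}$. Conservation of energy follows from the linear energy identity with a source in $L^1_tL^2$.
\end{proof}

Bounded finite energy data with $u_0(0)=0$ and another limit at infinity are handled by gluing with the one-dimensional solution of \eqref{psi} away from the axis.

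\begin{lem}\label{cook}
Let $k>0$ and $F\in L^2(\R)$. There is a linear wave $v$ with data in $H\times L^2$ such that $(v_t,v_r,v/r)-r^{-1/2}F(r-t)(1,-1,0)\to0$ in $L^2$ as $t\to\infty$.
\end{lem}

\begin{proof}
Suppose that $F=-\varphi'$ with $\varphi\in C_c^\infty$. Then $r^{-1/2}\varphi(r-t)$ has the required behavior, and solves the linear equation up to an error $O(t^{-2})$ in $L^2$. Duhamel's formula from $t=\infty$ gives $v$, whose conserved energy is $2\|F\|^2_{L^2(\R)}$. Such functions $F$ are dense.
\end{proof}

\section{Rigidity property}

In this section we prove Theorem \ref{th2}. Integrating \eqref{psi} along whole rays, we see that $\psi=\sqrt r\,U$ satisfies
\begin{equation}\label{NR}
\psi_t-\psi_r=-\q I_+U,\qquad\psi_t+\psi_r=\q I_-U .
\end{equation}
In particular $U$ is $C^1$ and $r^2e\le C$. Conversely, a bounded continuous function with bounded energy which satisfies \eqref{NR} meets all the hypotheses of Theorem \ref{th2}.

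We may assume that $U(t,\infty)=0$, and we let $k=|g'(0)|$, so that $f'(0)=k^2$. Adding the two equations \eqref{NR}, we get
\begin{equation}\label{V}
\sqrt r\,U_t(t,r)=\frac12\int_0^\infty\!\!\int_{-s}^s\frac{\big((f'(U)-\frac14)U_t\big)(t+\tau,r+s)}{(r+s)^{3/2}}\,d\tau ds .
\end{equation}

\begin{lem}\label{uc}
{\rm(i)} If $U_t=0$ on a wedge $\{r\ge R+|t-t_0|\}$, then $U_t\equiv0$.

{\rm(ii)} As $\lambda\to\infty$, $U(\lambda t,\lambda r)\to0$ in $C^1_\loc(\R\times(0,\infty))$.
\end{lem}

\begin{proof}
(i) Let $0<\e\le R/2$, and let $\mu$ be the supremum of $r|U_t|$ on the wedge of parameter $R-\e$. For $(t,r)$ in this wedge and each $s$, the integrand in \eqref{V} vanishes outside a set of $\tau$ of length $2\e$. Hence $\mu\le C\e\mu/R$, and $\mu=0$ if $\e/R$ is a small constant. By iteration, $U_t=0$ for $r>|t-t_0|$. The original wedge contains a wedge centered at any other time, so $U_t\equiv0$.

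(ii) The rescaled functions are locally uniformly Lipschitz. By dominated convergence in \eqref{NR}, a locally uniform limit satisfies \eqref{NR}, and the convergence holds in $C^1_\loc$. By \eqref{speed} and \eqref{ptw}, the limit vanishes for $r>|t|$. By (i), it is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2} when $k<1$]
If $R$ is large, $|f'(U)-\frac14|\le c<\frac34$ on the wedge $r\ge R+|t|$. Let $\mu$ be the supremum of $r|U_t|$ there. Since $\int_0^\infty s(r+s)^{-5/2}ds=\frac43r^{-1/2}$, \eqref{V} gives $\mu\le\frac43c\mu$. So $\mu=0$, and Lemma \ref{uc} applies.
\end{proof}

\subsection{The tail of the solution when $k\ge1$}

From now on $k\ge1$. Fix $\delta\in(0,1/2)$ such that $(k,k+\delta]$ contains no integer. For each integer $0\le j\le k$, the linear equation has the solution
\[ \Theta_j=\sum_{0\le i\le j/2}c_i\,t^{j-2i}r^{2i-k},\qquad c_0=1,\quad c_i=\frac{(j-2i+2)(j-2i+1)}{4i(i-k)}\,c_{i-1}. \]
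It is homogeneous of degree $j-k\le0$. Let $\q N$ be the span of these functions.

\begin{lem}\label{lin}
Let $\Omega=\{r\ge b,\ |t|\le a+a'r\}$, with $b>0$, $a\ge0$, $a'\ge1$. Suppose that $\Theta$ is continuous on $\Omega$, that $|\Theta|\le Cr^\delta$, and that $\Theta$ satisfies \eqref{NR} on $\Omega$ with $h(\Theta)=(\frac14-k^2)\Theta$. Then $\Theta\in\q N$.
\end{lem}

\begin{proof}
The rays appearing in \eqref{NR} stay in $\Omega$. Differentiating the formula for $\psi_t$ in $t$, we find by induction that $|\partial_t^j\psi|\le C_jr^{-\nu}$, where $\nu=j-\delta-1/2$. For $j\ge1$, $\partial_t^j\Theta$ satisfies the linear version of \eqref{V}. Therefore
\[ \sup r^\nu|\partial_t^j\psi|\le\frac{k^2-1/4}{\nu(\nu+1)}\sup r^\nu|\partial_t^j\psi| , \]
and $\partial_t^j\psi=0$ for large $j$.

Thus $\Theta$ is a polynomial in $t$, say of degree $n$. Its leading coefficient is a stationary solution of the linear equation, and is $O(r^{\delta-n})$. It must be a multiple of $r^{-k}$, and $n\le k$. We subtract a multiple of $\Theta_n$ and repeat this last step.
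\end{proof}

Define
\[ \Omega_R=\{r\ge R,\ |t|\le2r\},\qquad |V|_R=\sup_{\Omega_R}(R/r)^\delta|V|,\qquad\alpha(R)=|U|_R . \]
By Lemma \ref{uc}, we may assume that $\alpha>0$, and $U\to0$ uniformly on $\Omega_R$ as $R\to\infty$. From the definition, from \eqref{NR} and from $|h(U)|\le C|U|$,
\begin{equation}\label{alpha}
\alpha(R')\le(R'/R)^\delta\alpha(R)\ \text{ for }R'\ge R,\qquad r^2e\le C\alpha(r)^2\ \text{ for }|t|\le2r .
\end{equation}

\begin{lem}\label{tail}
Let $R_n\to\infty$. A subsequence of $U_n=U(R_nt,R_nr)/\alpha(R_n)$ converges in $C^1$, on compact subsets of $\Omega_1$, to some $\Theta\in\q N$. Moreover $\alpha(KR_n)/\alpha(R_n)\to|\Theta|_K$ for every $K\ge1$. In particular $|\Theta|_1=1$.
\end{lem}

\begin{proof}
The functions $U_n$ are bounded by $r^\delta$ on $\Omega_1$, and locally uniformly Lipschitz. We pass to the limit in \eqref{NR} by dominated convergence, and apply Lemma \ref{lin}. This proves the first statement, with $|\Theta|_1\le1$.

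Since $\q N$ has finite dimension and its elements are bounded on $\Omega_1$, all such limits are bounded there by one constant $C_0$. Fix $A\ge1$. It follows that $|U(t,AR)|\le2C_0\alpha(R)$ for $R$ large and $|t|\le2AR$. For $(t,r)\in\Omega_{AR}$ this gives
\[ |U(t,r)|\le2C_0\alpha(r/A)\le2C_0(r/AR)^\delta\alpha(R). \]
So $r^{-\delta}|U_n|\le2C_0A^{-\delta}$ on $\Omega_A$ for large $n$. Hence $r^{-\delta}U_n\to r^{-\delta}\Theta$ uniformly on $\Omega_1$, which gives the second statement.
\end{proof}

The tail is negligible compared with the second moment of the energy,
\[ I_R(t)=\int_0^Rr^2e(t,r)\,rdr . \]

\begin{lem}\label{small}
As $R\to\infty$, $R^2\alpha(R)^2=o\big(\sup_{|t|\le2R}I_R(t)\big)$.
\end{lem}

\begin{proof}
Otherwise there is $R_n\to\infty$ with $I_{R_n}(t)\le CR_n^2\alpha(R_n)^2$ for $|t|\le2R_n$. Let $U_n\to\Theta\neq0$ as in Lemma \ref{tail}, and let $0<b<1$. By Lemma \ref{uc}, $U(R_n\cdot)\to0$ uniformly on $[-2,2]\times[b,1]$, so $g^2(U)\ge U^2/2$ there for large $n$. Hence
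\[ \int_b^1\big(r^2(\partial_rU_n)^2+U_n^2\big)\,rdr\le C\qquad(|t|\le2), \]
with $C$ independent of $b$. In particular $|U_n|\le C_br^\delta$ on $\{r\ge b,\ |t|\le1+r\}$.

As in Lemma \ref{tail}, a subsequence converges on this set to an element of $\q N$, which must be $\Theta$. Letting $b\to0$, we get $\int_0^1\Theta(t,r)^2rdr\le C$ for $|t|\le1$. But $\Theta=\pi(t)r^{-k}+O(r^{2-k})$ as $r\to0$, where $\pi$ is a nonzero polynomial. As $k\ge1$, this is a contradiction.
\end{proof}

\subsection{The monotonicity formula}

Let $R$ be large. For $t\ge0$, set $\tau=t+2R$, $y=r/\tau$, $\gamma=(1-y^2)^{-1/2}$, and
\[ D(t)=\int_0^{\tau/2}\big((\gamma-1)e+y\gamma m\big)\,rdr,\qquad N(t)=\int_0^{\tau/2}\big(\tau-\sqrt{\tau^2-r^2}\big)e\,rdr . \]
We apply \eqref{mult} with $(v,w)=(\gamma-1,y\gamma)$, and then with $(v,w)=(\tau-\sqrt{\tau^2-r^2},0)$. All these weights vanish on the axis, so
\begin{align}
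D'(t)&=-\frac2\tau\int_0^{\tau/2}\gamma^3(U_t+yU_r)^2\,rdr+B(t,\tau/2),\label{D}\\
N'(t)&=-D(t)+O\big(r^2e|_{r=\tau/2}\big).\label{N}
\end{align}
The flux is
\[ B(t,r)=r\Big(\tfrac4{\sqrt3}\big(U_t+\tfrac12U_r\big)\big(\tfrac12U_t+U_r\big)-m-\tfrac12e\Big). \]
Also $|D(t)|\le C\tau^{-1}\int_0^{\tau/2}r^2e\,dr$. By Lemma \ref{uc} and dominated convergence,
\begin{equation}\label{Dinf}
D(t)\to0\quad\text{as }t\to\infty .
\end{equation}

\begin{lem}\label{flux}
For $R$ large, $\int_0^\infty\max\big(B(t,R+t/2),0\big)\,dt\le C\alpha(R)^2$.
\end{lem}

\begin{proof}
The line $r=R+t/2$ lies in $\Omega_R$, and $|B|\le C\alpha(r)^2/r$ on it. Let $K$ be a large constant, depending only on $k$ and $\delta$. We call $\rho$ \emph{slow} if $\alpha(K\rho)\ge\alpha(\rho)/2$. If no large $\rho$ is slow, then $\int_R^\infty\alpha(r)^2dr/r\le C\alpha(R)^2$ by \eqref{alpha}, and we are done. In the other case we use the following.

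\medskip
\emph{Claim.} If $\rho$ is large and slow, then $K\rho$ is slow, and $B(t,r)\le0$ when $K\rho\le r\le K^2\rho$ and $2-1/K\le t/r\le2$.
\medskip

Let $\rho_n\to\infty$ be slow, and let $\Theta$ be a limit given by Lemma \ref{tail}. Then $|\Theta|_1=1$ and $|\Theta|_K\ge1/2$. Write $\Theta=\Theta^0+\Theta^1$, where $\Theta^0$ is homogeneous of degree $0$ and $\Theta^1$ collects the terms of negative degree. There is $\beta=\beta(k)>0$ such that $|\Theta^1|+r|\nabla\Theta^1|\le CK^{-\beta}$ on $\Omega_K$. So $|\Theta|_K$ and $|\Theta|_{K^2}$ are both $|\Theta^0|_1+O(K^{-\beta})$. For $K$ large, we get $|\Theta^0|_1\ge1/3$ and $|\Theta|_{K^2}>\frac12|\Theta|_K$. Thus $K\rho_n$ is slow for large $n$.

Next, after rescaling, $rB/\alpha(\rho_n)^2$ converges locally uniformly to the same expression for $\Theta$, with $g(U)$ replaced by $k\Theta$. Write $\Theta^0=\Phi(z)$ with $z=t/r$. Then $(1-z^2)\Phi''-z\Phi'+k^2\Phi=0$, and therefore
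\[ (1-z^2)\Phi'(z)^2+k^2\Phi(z)^2=\Phi'(0)^2+k^2\Phi(0)^2\ge c>0 , \]
where $c$ does not depend on $K$. At $z=2$, we have $\Theta^0_t+\frac12\Theta^0_r=0$, and the value of $rB$ on $\Theta^0$ is
\[ 4\Phi'^2-\tfrac12\big(5\Phi'^2+k^2\Phi^2\big)=-\tfrac12\big((1-z^2)\Phi'^2+k^2\Phi^2\big)\le-\frac c2 . \]
In the region of the claim, its value on $\Theta$ is at most $-c/2+O(K^{-\beta}+K^{-1})<0$. This proves the claim.

Fix a large slow $\rho_0$. By the claim, every $K^n\rho_0$ is slow. On our line, $t/r=2-2R/r$. So if $R\ge\rho_0$, then $B\le0$ for $r\ge2KR$. By \eqref{alpha}, the part $R\le r\le2KR$ contributes at most $C\alpha(R)^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2} when $k\ge1$]
By \eqref{D}, \eqref{Dinf} and Lemma \ref{flux}, for all $t\ge0$,
\begin{equation}\label{diss}
\int_t^\infty\frac2\tau\int_0^{\tau/2}(U_t+yU_r)^2\,rdr\,dt'\le D(t)+C\alpha(R)^2 .
\end{equation}
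In particular $D\ge-C\alpha(R)^2$. By \eqref{N}, $N(t)\le N(0)+CR\alpha(R)^2$ for $0\le t\le2R$. The weight in $N$ is comparable to $r^2/R$. Arguing in the same way for $U(-t,r)$, we obtain
\[ \sup_{|t|\le2R}I_R(t)\le C\big(I_R(0)+R^2\alpha(R)^2\big). \]
Lemma \ref{small} then gives $R^2\alpha(R)^2=o(I_R(0))$. Consequently
\[ R\frac d{dR}I_R(0)=R^4e(0,R)\le CR^2\alpha(R)^2=o(I_R(0)), \]
and so $I_R(0)+R^2\alpha(R)^2=O(R^{1/2})$.

Finally, add \eqref{diss} at $t=0$ to the same inequality for $U(-t,r)$. The terms containing $m$ cancel, and the right-hand side is at most $C(R^{-2}I_R(0)+\alpha(R)^2)=O(R^{-3/2})$. Multiply by $R$ and let $R\to\infty$. On compact sets, $2R/\tau\to1$ and $y\to0$. Fatou's lemma gives $\iint U_t^2\,rdrdt=0$.
\end{proof}

\section{Proofs of Theorem \ref{th1} and Corollary \ref{cor1}}

Let $u$ be as in Theorem \ref{th1}, with $u^*$, $\ell$ and $F_\pm$ as in Section 2. If $T=\infty$, we define $\q R$ with $F=F_+/2$.

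\subsection{Extraction of the bubbles}

\begin{prop}\label{loc}
Let $t_n\to T$ and $0<\mu_n\le\varrho(t_n)$. A subsequence of $u_n=u(t_n+\mu_nt,\mu_nr)$ converges, locally uniformly on $\R\times(0,\infty)$, to a stationary solution $U$ of finite energy. If $\mu_n=o(\varrho(t_n))$, then $[u_n](0)\to[U]$ in $L^2_\loc$. If $\mu_n/\varrho(t_n)$ is bounded below, then $U=\ell$. Moreover, for each $\eta>0$, as $t\to T$,
\begin{equation}\label{ext}
\|[u](t)-\q R(t)\|_{L^2(r>\eta\varrho(t))}+\|u(t)-u_0^*\|_{L^\infty(r>\eta\varrho(t))}\to0 .
\end{equation}
\end{prop}

\begin{proof}
The energy bound makes the $u_n$ locally equicontinuous. So a subsequence converges locally uniformly to some $U$ with bounded energy, and $\q I_\pm u_n\to\q I_\pm U$ locally uniformly. The function $u_n$ satisfies \eqref{R} with $F_{\pm,n}(s)=\sqrt{\mu_n}F_\pm(\mu_ns\mp t_n)$.

If $\mu_n=o(\varrho(t_n))$, the rescaled time intervals exhaust $\R$, and $F_{\pm,n}\to0$ in $L^2_\loc$. So $U$ satisfies \eqref{NR}, and the derivatives converge in $L^2_\loc$ at each time. By Theorem \ref{th2}, $U$ is stationary.

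In the other case, we may take $\mu_n=\varrho(t_n)$ and assume $\ell=0$. We move the origin of time to $0$ if $T=\infty$, and to $T$ if $T<\infty$. Then $U=0$ on the half-plane where $u$ was extended. By \eqref{speed}, applied from this origin, $U=0$ also for $r>|t|$. So \eqref{NR} holds trivially on that half-plane. It holds on the other one because $F_{\pm,n}$ tends weakly to $0$. Thus $U$ is stationary, and $U=0$.

Inserting this in \eqref{R} gives \eqref{ext} in the region $\eta\varrho\le r\le4\varrho$. If $T=\infty$, the region $r\ge4\varrho$ has energy at most $E_t^\infty(u(0))\to0$. If $T<\infty$, then $E_{4\varrho}^{r_0}(u(t))\le E_0^{r_0+T-t}(u^*)$ is small with $r_0$, and $u(t)\to u^*$ for $r\ge r_0$. Together with \eqref{ptw}, this proves \eqref{ext}.
\end{proof}

Let $x=\log r$ and $\bar u(t,x)=\int_x^{x+1}u(t,e^{x'})dx'$. Both $\bar u$ and $\partial_x\bar u$ are continuous. Let $\q M$ be the set of midpoints of pairs of consecutive zeros of $g$. We normalize harmonic maps by $\bar Q(0)\in\q M$, and consider
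\[ S(t)=\{x\le\log\varrho(t):\ \bar u(t,x)\in\q M\}. \]
If $t_n\to T$ and $x_n\in S(t_n)$, Proposition \ref{loc} shows that $e^{x_n}=o(\varrho(t_n))$, and that $u(t_n,e^{x_n}\cdot)$ converges along a subsequence to a normalized harmonic map. Hence, for $t$ close to $T$, $\partial_x\bar u\ne0$ on $S(t)$, and $S(t)$ stays away from $\log\varrho(t)$. It is also bounded below, locally uniformly in $t$.

By the implicit function theorem, $S(t)=\{\log\lambda_1(t)<\dots<\log\lambda_J(t)\}$, with $J$ constant and $\lambda_j$ continuous. The value of $\bar u$ and the sign of $\partial_x\bar u$ at $\log\lambda_j(t)$ are constant. They determine a normalized harmonic map $Q_j$, and
\begin{equation}\label{core}
u(t,\lambda_j(t)\cdot)\to Q_j\ \text{ in }H^1_\loc,\qquad\lambda_j(t)u_t(t,\lambda_j(t)\cdot)\to0\ \text{ in }L^2_\loc .
\end{equation}
As $\bar Q_j$ meets $\q M$ only once, and transversally, \eqref{r1} follows.

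For $L>1$, define the necks $\q A_j=[L\lambda_j,\lambda_{j+1}/L]$, $0\le j\le J$, with $\lambda_0=0$. In the rest of this section, $o(1)$ denotes a quantity which tends to $0$ when $t\to T$ first, and then $L\to\infty$.

On the necks, the distance from $u$ to $\q Z$ is uniformly $o(1)$. Otherwise Proposition \ref{loc} would produce a harmonic map, and hence a point of $S(t)$, at a scale separated from all the $\lambda_j$. By connectedness, $u=\ell_j+o(1)$ on $\q A_j$ for a single zero $\ell_j$. Necessarily $\ell_j=Q_j(\infty)=Q_{j+1}(0)$, $\ell_0=u(0,0)$ and $\ell_J=\ell$. With \eqref{ext} and \eqref{core}, this proves \eqref{r3}.

\subsection{The energy in the necks}

Let
\[ \kappa(t)=\int_0^{\varrho(t)}u_t^2\,rdr,\qquad b_j(t)=\int_{\q A_j}u_r^2\,rdr,\qquad c_j(t)=\int_{\q A_j}\frac{g^2(u)}{r^2}\,rdr, \]
and $b=\sum b_j$, $c=\sum c_j$. By \eqref{ext} and conservation of energy, $E_0^{\varrho(t)}(u(t))$ has a limit $\q E$. By \eqref{core},
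\begin{equation}\label{const}
\kappa+b+c=\q E-\sum_jE(Q_j)+o(1).
\end{equation}
The main term on the right is a constant. To prove that it vanishes, we may therefore average in time.

Let $t_n\to T$ and $\varrho_n=\varrho(t_n)$, and denote by $\langle\cdot\rangle$ the mean over $[t_n,t_n+\varrho_n]$. Let $\chi_n=\chi(r/\varrho_n)$, where $\chi$ is a smooth cut-off equal to $1$ on $[0,1/4]$ and to $0$ on $[1/2,\infty)$. By \eqref{ext}, the energy in $r\le\varrho(t)$ concentrates at $r\ll\varrho_n$ on this time interval. Thus in the next three identities the terms containing $\chi_n'$ tend to $0$, and so do the endpoint terms after division by $\varrho_n$.

First, \eqref{vir} with $\beta=\chi_n$ gives $\langle\kappa\rangle\to0$.

Second, take $\beta=\chi_n\min(\log(\varrho_n/r),A)$ in \eqref{vir}, drop the nonpositive kinetic term, and let $A\to\infty$. We get $\langle\int_0^\varrho\sigma\,rdr\rangle\ge-o(1)$. As $\sigma=0$ for a harmonic map,
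\begin{equation}\label{cb}
\langle c\rangle\le\langle b\rangle+o(1).
\end{equation}

Third, let $\phi$ be a smooth function, equal to $\rho-\rho_0$ near each simple zero $\rho_0$ of $g$, and to $0$ near the other zeros. Then $|\phi(u)|\le C|g(u)|$, so there is no term on the axis in
\[ \frac d{dt}\int\chi_nu_t\phi(u)\,rdr=\int\chi_n\Big(\phi'(u)(u_t^2-u_r^2)-\frac{f(u)\phi(u)}{r^2}\Big)rdr-\int\chi_n'u_r\phi(u)\,rdr . \]
Hence
\begin{equation}\label{P}
\langle P\rangle\to0,\qquad\text{where}\quad P(t)=\int_0^{\varrho(t)}\Big(\phi'(u)u_r^2+\frac{f(u)\phi(u)}{r^2}\Big)rdr .
\end{equation}
For a harmonic map, the integrand is $\partial_r(rQ_r\phi(Q))$, so the bubbles contribute $o(1)$ to $P$. The neck $\q A_j$ contributes at least $b_j$ if $g'(\ell_j)\ne0$, and nothing otherwise. Therefore $\langle b_j\rangle=o(1)$ whenever $g'(\ell_j)\ne0$.

Degenerate zeros require another argument. Introduce the maximal function
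\[ F^*(t)=\sup_{s>0}\frac1s\int_{-s}^s\big(|F_+(s'-t)|+|F_-(s'+t)|\big)ds' . \]

\begin{lem}\label{deg}
Suppose that $g'(\ell_j)=0$, and let $A>0$. Then $b_j(t)=o(1)$ along the times for which $F^*(t)\le A\varrho(t)^{-1/2}$.
\end{lem}

\begin{proof}
We show that $u(t)$ is close in the neck to an exact stationary solution. Assume $\ell_j=0$, so that $f'(0)=0$. Let $\eta>0$ be so small that $|f'|\le1/100$ on $[-2\eta,2\eta]$, and that $|Q_j(1)|>2\eta$ if $j\ge1$. Fix $L_0$ such that, for $t$ close to $T$, $|u(t,r)|\le\eta$ between $r_1=L_0\lambda_j$ and $R=\lambda_{j+1}/L_0$. If $j=0$, we let $r_1>0$ be arbitrarily small; the constants will not depend on it.

\emph{Step 1: the oscillation in time.} Let $\omega(r)=\sup_{|t'-t|\le r}|u(t',r)-u(t,r)|$. By Proposition \ref{loc}, $\omega\le\eta$ on $(0,\varrho(t)]$ if $t$ is close to $T$. We integrate in time the formula for $\psi_t$ given by \eqref{R}. The rays involved stay in $\{(t',r'):|t'-t|\le r'\}$, and $|h'|\le0.26$ on $[-2\eta,2\eta]$. So for $r_1\le r\le R$,
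\[ \omega(r)\le C_A(r/R)^{1/2}+0.26\sqrt r\int_r^R\omega(s)s^{-3/2}ds . \]
Take the supremum of $(R/r)^{1/8}\omega(r)$. Since $0.26\times\frac83<1$, we obtain $\omega(r)\le C_A(r/R)^{1/8}$.

\emph{Step 2: a perturbed ODE.} At time $t$, let
\[ z(r)=-\frac{u(t,r)}2+\sqrt r\int_r^\infty h(u(t,s))s^{-3/2}ds,\qquad n=u_x-z . \]
Then $|z|\le C$, and differentiation gives
\[ u_x=z+n,\qquad z_x=f(u)-n/2 . \]
In the formula for $\psi_r$ given by \eqref{R}, replace $u(t\pm s,r+s)$ by $u(t,r+s)$. By Step 1,
\[ |n|\le\sqrt r\big(|F_+(r-t)|+|F_-(r+t)|\big)+C_A(r/R)^{1/8}. \]
Thus the integral of $|n|\,dx$ over the part of the neck between $r/2$ and $r$ is at most $C_A(r/R)^{1/8}$.

Let $\tilde u$ solve $\tilde u_{xx}=f(\tilde u)$, with $(\tilde u,\tilde u_x)=(u,z)$ at $r_1$. Let $d=\frac1{10}|u-\tilde u|+|z-\tilde u_x|$. As long as $|\tilde u|\le2\eta$, we have $d_x\le\frac1{10}d+|n|$. Since $\frac1{10}<\frac18$, this gives $d\le C_A(r/R)^{1/8}$. For $L$ large, it follows that $|\tilde u|\le2\eta$ and $|\tilde u_x|\le C$ on $\q A_j$, and
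\begin{equation}\label{shadow}
\int_{\q A_j}|u_x-\tilde u_x|^2dx=o(1).
\end{equation}
Here we used $\int_0^{\varrho(t)}(|F_+(r-t)|^2+|F_-(r+t)|^2)dr\to0$. If $j=0$, we let $r_1\to0$ and take for $\tilde u$ a limit of these solutions; it satisfies the same bounds.

\emph{Step 3: turning points.} Suppose that $\tilde u$ is not constant and that $\tilde u_x$ vanishes twice in $\q A_j$. By reflection, $\tilde u$ is periodic, with values in $[-2\eta,2\eta]$. If $j=0$, this is impossible, because $\tilde u\to0$ as $r\to0$. If $j\ge1$, then $(u,z)(r_1)\to(Q_j,r\partial_rQ_j)(L_0)$ as $t\to T$, by \eqref{core} and \eqref{NR} for $Q_j$. So $\tilde u$ is close to $Q_j(1)$ at $r=\lambda_j$, which is again impossible.

Hence the total variation of $\tilde u$ on $\q A_j$ is at most $8\eta$, and $\int_{\q A_j}\tilde u_x^2dx\le C\eta$. By \eqref{shadow}, $b_j\le C\eta+o(1)$, and $\eta$ is arbitrary.
\end{proof}

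\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{th1}]
By the Hardy-Littlewood maximal inequality, the times excluded in Lemma \ref{deg} form a proportion at most $C/A^2$ of $[t_n,t_n+\varrho_n]$. As $A$ is arbitrary, $\langle b_j\rangle=o(1)$ for every $j$. With \eqref{cb} and \eqref{const}, we get $\q E=\sum E(Q_j)$. Then \eqref{const} says that $\kappa+b+c=o(1)$, without averaging. Together with \eqref{ext} and \eqref{core}, this is \eqref{r2}.

Suppose now that all the $\ell_j$ are simple zeros. If $T=\infty$, take the linear wave given by Lemma \ref{cook}. The derivatives in \eqref{r4} are controlled by \eqref{r2}, and it remains to estimate the first component in $L^2(dr/r)$.

For $\lambda_j/L\le r\le L\lambda_j$, we use \eqref{r3}. On $\q A_j$, we have $|u-\ell_j|\le C|g(u)|$, and the harmonic maps reach their limits at a power rate. In the region $r\ge\varrho/L$, the bound $|u-\ell|\le C|g(u)|$ and \eqref{ext} suffice if $T=\infty$. If $T<\infty$, they suffice for $r\le r_0$ with $r_0$ small. For $r\ge r_0$, we use $\|u(t)-u_0^*\|_{L^2}\le C(T-t)$.
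\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Let $u$ be the maximal wave map given by Lemma \ref{lwp}. By \eqref{ptw}, $|G(u)|\le E/4<E_*/2$, so $u$ stays in a compact subset of $(C^-,C^+)$. Theorem \ref{th1} applies, and $J=0$.

If $T<\infty$, \eqref{r4} shows that $(u,u_t)$ converges in $H\times L^2$, and Lemma \ref{lwp} extends $u$ beyond $T$. So $T=\infty$, and \eqref{r4} is scattering. For $t_0$ large, the linear evolution of $(u,u_t)(t_0)$ is then small in $X([t_0,\infty))$, and Lemma \ref{lwp} gives $u\in X(\R^+)$. Negative times are similar. Finally $u$ is bounded and $\iint u^2r^{-2}drdt\le\|u\|_X^2$.
\end{proof}

\section{Proof of Theorem \ref{th3}}

Let $f=\frac12\nabla g^2$, and let $\q Z$ be the set of zeros of $Y$. The equation is
\[ D_tu_t-D_ru_r-\frac1ru_r=-\frac{f(u)}{r^2}, \]
and $|f|\le Cg$. The identities \eqref{mult}, \eqref{speed} and \eqref{vir} hold, with scalar products. The bound $|\partial_rg^2(u)|\le Cre$ replaces \eqref{ptw}. In suitable normal coordinates $z$ at a point of $\q Z$, the Christoffel symbols are $O(|z|)$, and
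\begin{equation}\label{normal}
g^2=\sum k_i^2z_i^2+O(|z|^4),\qquad f_i=k_i^2z_i+O(|z|^3).
\end{equation}
The $k_i$ are the weights of the action. They are integers, and $k_i\ge1$ because the zero is isolated.

\medskip
\emph{Step 1: transport.} Let $p=\sqrt r(u_t+u_r)$ and $q=\sqrt r(u_t-u_r)$. Then
\begin{equation}\label{pq}
(D_t+D_r)q=\frac p{2r}-\frac{f(u)}{r^{3/2}},\qquad(D_t-D_r)p=-\frac q{2r}-\frac{f(u)}{r^{3/2}} .
\end{equation}
Let $\Pi_s$ be the parallel transport along an outgoing ray, from $u(t+s,r+s)$ back to $u(t,r)$. We have
\begin{equation}\label{par}
q(t,r)=\Pi_Sq(t+S,r+S)-\int_0^S\Pi_s\Big(\frac p{2(r+s)}-\frac{f(u)}{(r+s)^{3/2}}\Big)ds ,
\end{equation}
and a similar formula for $p$ along incoming rays, backward in time. The energy flux $\int(|p|^2+g^2/r)$ along the ray is at most $E_r^\infty(u(t))$. So the integral in \eqref{par} is at most $C(E_r^\infty(u(t))/r)^{1/2}$.

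If $T<\infty$, it follows that $\nabla u$ is bounded on compact subsets of $[0,T]\times(0,\infty)$. So $u$ extends smoothly to $t=T$, $r>0$, which defines $u^*$. In all cases, as in Lemma \ref{rays}, there are nonnegative $F_\pm\in L^2(\R)$ with
\begin{equation}\label{pqb}
|q|\le F_+(r-t)+Cr^{-1/2},\qquad|p|\le F_-(r+t)+Cr^{-1/2}.
\end{equation}

The integral in \eqref{par} is stable under limits. Suppose that $u_n\to U$ locally uniformly, with bounded fluxes, and that $(t_n,r_n)\to(t,r)$. The curves $s\mapsto u_n(t_n+s,r_n+s)$ converge locally uniformly, and weakly in $H^1_\loc$. The transports along them solve linear ODEs whose coefficients converge weakly in $L^2_\loc$, so they converge locally uniformly. Since $p_n/\sqrt r$ is the velocity of the curve, the integrals converge. Their tails beyond $S$ are uniformly $O(S^{-1/2})$.

We now call $U$ \emph{non-radiative} if it has bounded energy and fluxes, and satisfies \eqref{par} and its analogue for $p$ with $S=\infty$ and no first term. By the stability just proved, such a map is $C^1$, and locally uniform limits of such maps, with a common energy bound, are non-radiative and are $C^1_\loc$ limits. The conservation laws for $U$ follow from \eqref{pq}.

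\medskip
\emph{Step 2: non-radiative maps are stationary.} By Step 1, $r^2e(t,r)\le CE_r^\infty(U(t))$. By Gronwall's lemma in $r$, if $E_R^\infty(U(t))=0$ for one $R$, then $E(U(t))=0$. So a non-radiative map equal to a point of $\q Z$ on a wedge is constant. When $k\ge1$, Lemma \ref{uc}(i) was only used in this form. In particular Lemma \ref{uc}(ii) holds.

It follows that, for $R$ large, $U$ is close to $U(t,\infty)$ and $r|\nabla U|$ is small on $\Omega_R$, and on the dilates by $R$ of the sets used in Lemma \ref{small}. There, by \eqref{normal}, $\psi_i=\sqrt r\,z_i(U)$ solves
\[ \partial_t^2\psi_i-\partial_r^2\psi_i=r^{-3/2}\big((\tfrac14-k_i^2)z_i+o(1)|z|\big), \]
and $\nabla\psi_i=O(r^{-1/2})$. So \eqref{NR} holds on these sets with this right-hand side.

Take for $\q N$ the product of the spaces associated with the $k_i$. Lemma \ref{lin} applies to each component, and Lemmas \ref{tail} and \ref{small} follow as before. In Lemma \ref{flux}, the limiting form $rB$ is the sum of the forms computed there, one for each component, so it is again negative on $\Theta^0$. The rest of Section 4.2 only uses \eqref{mult}. Hence $U_t=0$.

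\medskip
\emph{Step 3: Proposition \ref{loc} holds.} Consider the rescaled maps $u_n$. By \eqref{pqb}, the first term in \eqref{par} has local $L^2$ norm at most $CS^{-1/2}+o(1)$ as $n\to\infty$. If the ray ends at time $0$ or $T$, this term is the rescaled data there, which tend to $0$. With Step 1, we get strong $L^2_\loc$ convergence of $p_n$ and $q_n$ at each time, and a non-radiative limit. The only exception occurs when $T=\infty$ and $\mu_n\sim t_n$. Then $q_n$ converges weakly, and strongly away from the cone $r=t$, which is enough to identify the limit. By Step 2, the proof of Proposition \ref{loc} applies, except for the description of $q$ near this cone.

Along the ray $r=t+s$, $u$ tends to $\ell$, and $|q|$ is bounded. In normal coordinates, the connection term in \eqref{pq} is $O(g(u)|p||q|r^{-1/2})$, which is integrable by the flux bound. So $q(t,t+s)$ has a limit $2F(s)\in T_\ell M$, with $2|F|\le F_+$. By \eqref{pqb}, the convergence holds in $L^2(|s|<A)$ for each $A$, and
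\[ \int_{A<|r-t|<\theta t}|q|^2dr\le2\int_{|s|>A}F_+^2ds+C\theta\qquad(0<\theta<1/2). \]
Letting $A\to\infty$ and $\theta\to0$ gives \eqref{ext}. As before, $E_0^{\varrho(t)}(u(t))$ has a limit $\q E$.

\medskip
\emph{Step 4: bubbles, and one good sequence.} Let $\phi$ be a vector field equal to $\frac12\nabla|z|^2$ near each point of $\q Z$. By \eqref{normal}, on small closed balls of radius $\eta_0$ around these points,
\begin{equation}\label{convex}
\langle\nabla_v\phi,v\rangle+\langle f,\phi\rangle\ge c(|v|^2+g^2).
\end{equation}
For a harmonic map $Q$, we have $|Q_x|=g(Q)$. In these balls, the left side of \eqref{convex} with $v=Q_x$ is $\frac12\partial_x^2|z(Q)|^2$. So $Q$ must leave the balls, and its energy is bounded below.

Given $t_n\to T$, we apply Proposition \ref{loc} at mutually separated scales where $u(t_n)$ lies outside the balls, as long as there are any. This stops after finitely many steps. Along a subsequence, we obtain $Q_1,\dots,Q_J$ and scales satisfying \eqref{r1} and \eqref{core}. Any limit taken in the necks stays in a ball, so it is constant, and \eqref{r3} follows. We call $\sum E(Q_j)\le\q E$ the \emph{bubble energy} of the subsequence. If it equals $\q E$, then \eqref{r2} holds.

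The proofs of $\langle\kappa\rangle\to0$ and \eqref{P} are unchanged, with $\phi'(u)u_r^2$ replaced by $\langle\nabla_{u_r}\phi,u_r\rangle$. So there are times $t_n\to T$ with $\limsup(\kappa+P)(t_n)\le0$. The bubbles do not contribute to $P$, and \eqref{convex} holds in the necks. Hence a subsequence of these times has bubble energy $\q E$.

\medskip
\emph{Step 5: the bubble energies form an interval.} Let $\zeta_\eta:M\to[0,1]$ be continuous, equal to $0$ within distance $\eta$ of $\q Z$ and to $1$ beyond distance $2\eta$. Let $\q E_\eta(t)=\int_0^{\varrho(t)}\zeta_\eta(u)e\,rdr$, a continuous function of $t$.

By \eqref{convex}, during one visit to a ball of radius $\eta_0$, a harmonic map has energy $O(\eta^2)$ in $\{|z|\le2\eta\}$. The number of visits which reach $\{|z|\le\eta_0/2\}$ is bounded in terms of the energy. So along a subsequence with bubble energy $\q E'$,
\begin{equation}\label{eta}
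\q E'-C\eta^2\le\lim\q E_\eta(t_n)\le\q E' .
\end{equation}
In particular $\limsup_{t\to T}|\q E_{\eta'}-\q E_\eta|\le C\eta^2$ for $\eta'<\eta$.

Suppose that some bubble energy $\q E'$ is less than $\q E$, and let $\q E'<\q E''<\q E$. By \eqref{eta} and Step 4, for large $n$ the function $\q E_{1/n}$ takes the value $\q E''$ at times arbitrarily close to $T$. Choose such times $t_n\to T$ so late that $|\q E_{1/i}(t_n)-\q E''|\le C/i^2+1/n$ for all $i\le n$. By \eqref{eta}, a subsequence has bubble energy $\q E''$. Thus every number in $(\q E',\q E)$ is a finite sum of energies of harmonic maps.

\medskip
\emph{Step 6: these sums form a null set.} Harmonic maps are orbits of the Hamiltonian system $D_xQ_x=f(Q)$ on $T^*M$, which join two hyperbolic equilibria $(\ell,0)$ and $(\ell',0)$. The unstable manifold $\Lambda$ of $(\ell,0)$ is an immersed, simply connected Lagrangian submanifold. On it, the Liouville form is the differential of the smooth function $S^-=\int_{-\infty}^0|Q_x|^2dx$. Likewise, the local stable manifold of $(\ell',0)$ is the graph of $-dS^+$, where $S^+=\int_0^\infty|Q_x|^2dx$ is a smooth function defined near $\ell'$ in $M$.

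Let $\pi:T^*M\to M$ be the projection, and consider $S^-+S^+\circ\pi$ on the open subset of $\Lambda$ where it is defined. Its differential vanishes at each point which lies on the local stable manifold, and its value there is $E(Q)/2$. So every finite sum of energies is a critical value of one of countably many smooth functions, defined on products of such open sets. By Sard's theorem, these sums form a set of measure zero.

By Step 5, every bubble energy therefore equals $\q E$. By Step 4, this proves Theorem \ref{th3}.\qed

\begin{thebibliography}{99}
\bibitem{CHS} X. Chen, J. Holmer and S. Shen, \emph{Conformal soliton resolution for the 3D energy-critical wave equation: elliptic and geometric equivalences}, arXiv:2612.11685.
\bibitem{CTZ} D. Christodoulou and A. S. Tahvildar-Zadeh, \emph{On the asymptotic behavior of spherically symmetric wave maps}, Duke Math. J. 71 (1993).
\bibitem{CDKM1} C. Collot, T. Duyckaerts, C. Kenig and F. Merle, \emph{Soliton resolution for the radial quadratic wave equation in six space dimensions}, arXiv:2201.01848.
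\bibitem{CDKM2} C. Collot, T. Duyckaerts, C. Kenig and F. Merle, \emph{On classification of non-radiative solutions for various energy-critical wave equations}, arXiv:2211.16085.
\bibitem{Co} R. C\^ote, \emph{On the soliton resolution for equivariant wave maps to the sphere}, Comm. Pure Appl. Math. 68 (2015).
\bibitem{CKLS} R. C\^ote, C. Kenig, A. Lawrie and W. Schlag, \emph{Characterization of large energy solutions of the equivariant wave map problem: I}, Amer. J. Math. 137 (2015).
\bibitem{CKM} R. C\^ote, C. Kenig and F. Merle, \emph{Scattering below critical energy for the radial 4D Yang-Mills equation and for the 2D corotational wave map system}, Comm. Math. Phys. 284 (2008).
\bibitem{DKMM} T. Duyckaerts, C. Kenig, Y. Martel and F. Merle, \emph{Soliton resolution for critical co-rotational wave maps and radial cubic wave equation}, Comm. Math. Phys. 391 (2022).
\bibitem{DKM} T. Duyckaerts, C. Kenig and F. Merle, \emph{Classification of radial solutions of the focusing, energy-critical wave equation}, Camb. J. Math. 1 (2013).
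\bibitem{Je} J. Jendrej, \emph{Construction of two-bubble solutions for energy-critical wave equations}, Amer. J. Math. 141 (2019).
\bibitem{JL} J. Jendrej and A. Lawrie, \emph{Soliton resolution for energy-critical wave maps in the equivariant case}, J. Amer. Math. Soc. 38 (2025).
\bibitem{JK} H. Jia and C. Kenig, \emph{Asymptotic decomposition for semilinear wave and equivariant wave map equations}, Amer. J. Math. 139 (2017).
\bibitem{KM} C. Kenig and F. Merle, \emph{Global well-posedness, scattering and blow-up for the energy-critical focusing non-linear wave equation}, Acta Math. 201 (2008).
\bibitem{LO} A. Lawrie and S.-J. Oh, \emph{A refined threshold theorem for $(1+2)$-dimensional wave maps into surfaces}, Comm. Math. Phys. 342 (2016).
\bibitem{OT} S.-J. Oh and D. Tataru, \emph{The threshold conjecture for the energy critical hyperbolic Yang-Mills equation}, Ann. of Math. 194 (2021).
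\bibitem{Ro} C. Rodriguez, \emph{Threshold dynamics for corotational wave maps}, Anal. PDE 14 (2021).
\bibitem{STZ92} J. Shatah and A. S. Tahvildar-Zadeh, \emph{Regularity of harmonic maps from the Minkowski space into rotationally symmetric manifolds}, Comm. Pure Appl. Math. 45 (1992).
\bibitem{STZ94} J. Shatah and A. S. Tahvildar-Zadeh, \emph{On the Cauchy problem for equivariant wave maps}, Comm. Pure Appl. Math. 47 (1994).
\bibitem{ST} J. Sterbenz and D. Tataru, \emph{Regularity of wave-maps in dimension $2+1$}, Comm. Math. Phys. 298 (2010).
\bibitem{Str} M. Struwe, \emph{Equivariant wave maps in two space dimensions}, Comm. Pure Appl. Math. 56 (2003).
\end{thebibliography}

\end{document}
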